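\documentclass{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Def}{Definition}[section]
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Rem}[Def]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\SSp}{\mathbb{S}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}

\title{Uniqueness of One-Sided Smoothings of Singular Cones}
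\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, up to dilation, each side of a minimizing hypercone contains only one other minimizing boundary in three cases: cylinders over an arbitrary regular cone, all cones in $\RR^9$, and cones whose singularities away from the vertex are modeled on strictly stable, strictly minimizing cones. We also prove that the self-expander inside a non-minimizing viscosity mean convex cone is unique, with no regularity assumption on the cone. This settles the splitting case of one question of Z.~Wang, and a second question of his in full.
\end{abstract}
\maketitle

\section{Introduction}
Call a hypercone \textit{regular} if it is smooth away from its vertex. Hardt and Simon \cite{HS85} proved that each side of a regular minimizing hypercone contains a smooth minimizing hypersurface, which is unique up to dilation. Wang \cite[Theorem 1.1]{Wan22} extended the existence statement to every minimizing hypercone $\bC=\partial E\subset\RR^{n+1}$: there is a smooth, properly embedded minimizing hypersurface $S\subset\Int(E)$ which is a radial graph over $\Int(E)\cap\SSp^n$. We call any such $S$ a \textbf{leaf}.

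Wang left uniqueness open, and singled out the splitting case $\bC=\bC_0\times\RR^k$ with $\bC_0$ regular. The strongest result we know is due to Edelen and Sz\'ekelyhidi \cite{ES23}. Extending work of Simon \cite{Sim21}, they settled the splitting case when $\bC_0$ is strictly stable and strictly minimizing. Their theorem also allows non-minimizing competitors of density less than twice that of $\bC$, which we do not consider. Uniqueness for all cones was claimed in \cite{Loh18}, but \cite{Wan22} regards that proof as apparently incomplete, and recent work \cite{Niu26} treats the question as open. We make no use of \cite{Loh18}.

We remove both strictness assumptions from the splitting case, and we also treat cones that are not cylinders. Recall that a minimizing hypercone $\bK^m$, possibly singular, is \textit{strictly stable} if for some $c>0$
\[
\int_{\bK}|\nabla u|^2-|A_\bK|^2u^2\ge c\int_\bK|X|^{-2}u^2,\qquad\forall u\in C^1_c(\Reg\bK).
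\]
It is \textit{strictly minimizing} if, for some $c>0$, every integral current which has the same boundary as $\bK\cap\BB_1$ and avoids $\BB_\eps$ has mass at least $\area(\bK\cap\BB_1)+c\eps^m$.

\begin{Def}\label{Def_strict}
Call $\bC$ \textbf{strict at} $z\in\bC\cap\SSp^n$ if there is a finite list of strictly stable, strictly minimizing hypercones $\bK$ without translation symmetry such that the following holds. Every limit of $(\bC-z_i)/s_i$, where $\bC\ni z_i\to z$ and $s_i\to0$, is a hyperplane or is congruent to some $\bK\times\RR^k$.
\end{Def}

\begin{Thm}\label{Thm_Min}
Let $E\subset\RR^{n+1}$ be a closed cone whose boundary $\bC$ is minimizing, and let $S\subset\Int(E)$ be a leaf. Assume one of the following.
\begin{enumerate}[(1)]
\item $\bC=\bC_0\times\RR^k$, where $\bC_0$ is any regular minimizing hypercone.
\item $n+1\le9$.
\item $\bC$ is strict at every point of $\bC\cap\SSp^n$.
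\end{enumerate}
Then every minimizing boundary contained in $E$ is either $\bC$ or $\lambda S$ for some $\lambda>0$.
\end{Thm}

In (3) nothing is required at the vertex, and the models $\bK$ may themselves have non-isolated singularities. For example, (3) applies to the cones $\{\operatorname{Re}\det Z=0\}\subset\mathbb C^{m\times m}$, which Cui \cite{Cui26} showed to be minimizing; see Remark \ref{Rem_det}.

When $E$ is mean convex but not minimizing, a self-expander, that is, a solution of $\vec H=X^\perp/2$, takes the place of the leaf. Ding \cite{Din20} proved its existence and uniqueness for $C^{3,\alpha}$ cones. Wang \cite[Theorems 1.2 and 5.3]{Wan22} proved existence for all cones that are mean convex in the viscosity sense, and again left uniqueness open. Here no extra hypothesis is needed.

\begin{Thm}\label{Thm_Exp}
Let $E\subsetneq\RR^{n+1}$ be a closed viscosity mean convex cone with connected interior, whose boundary is not minimizing in $E$. Then $\Int(E)$ contains exactly one smooth self-expander which is properly embedded in $\RR^{n+1}$ and asymptotic to $\partial E$.
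\end{Thm}

For $\Sigma$ to be asymptotic to $\partial E$ we only ask that all limit points of $\Sigma/R$, as $R\to\infty$, lie in $\partial E$. Competitors need not be mean convex, stable or graphical.

Most of Theorem \ref{Thm_Min} comes from a criterion valid for arbitrary minimizing hypercones. It involves only the Jacobi field $\phi:=X\cdot\nu_S>0$ of a single leaf. Say that $S$ satisfies \textbf{(RH)} at $z\in\bC\cap\SSp^n$ if there are $p>2$ and $\delta,C>0$ such that
\begin{equation}\label{Equ_RH}
s^{-n}\int_{S\cap\BB_s(Y)}\phi^p\le C\phi(Y)^p\qquad\text{whenever }Y\in S,\ \ \Big|\frac Y{|Y|}-z\Big|<\delta,\ \ 0<s\le\delta|Y|.
\end{equation}

\begin{Thm}[cf.\ Section \ref{Sec_Crit}]\label{Thm_Crit}
Let $\bC=\partial E$ be any minimizing hypercone. If some leaf $S$ satisfies (RH) at every point of $\bC\cap\SSp^n$, then the conclusion of Theorem \ref{Thm_Min} holds.
\end{Thm}

Inequality \eqref{Equ_RH} always holds for $p<n/(n-2)$, by the weak Harnack inequality. We do not know whether it always holds for some $p>2$, and \textit{we do not prove uniqueness for every minimizing hypercone}. For $\bC_0\times\RR^k$, condition (RH) would fail if the leaf of $\bC_0^{n_0}$ decayed like $|x|^\gamma$ with $\gamma\le-n_0/2$. That part of Theorem \ref{Thm_Min}\,(1) is proved by a different method.

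\subsection*{Sketch of the Proofs.}
Given a competitor, record the first and last points at which each ray meets it. These two envelopes are a supersolution and a subsolution of the radial graph equation. That equation has divergence form, so they can be compared with a known solution by integration by parts, and no curvature bound enters. For self-expanders the zeroth order term makes the comparison strong enough to beat the Gaussian weight. For minimizers we obtain a Caccioppoli inequality on $S$ with weight $\phi^2$, and (RH) supplies the matching Sobolev inequality. Thus a competitor cannot move away from a leaf only near $\Sing\bC$, while elsewhere the classical Harnack inequality applies. For cylinders with rapidly decaying leaves, we show that the parameter of the foliation, restricted to a competitor, satisfies Laplace inequalities on the axis in a blow-down limit. A two-point maximum principle then forces it to be constant.

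\subsection*{Organization of the Paper.}
Section \ref{Sec_Pre} collects background and introduces the envelopes. Section \ref{Sec_Exp} gives a comparison principle for self-expanders, and Section \ref{Sec_Crit} proves Theorem \ref{Thm_Crit}. Section \ref{Sec_RH} verifies (RH), and Section \ref{Sec_Fast} treats rapidly decaying leaves. Theorems \ref{Thm_Min} and \ref{Thm_Exp} are deduced in Section \ref{Sec_Pf}. Two auxiliary functions are built in Appendix \ref{Sec_App}.

\section{Preliminaries}\label{Sec_Pre}
We use the following conventions.
\begin{itemize}
\item $\BB_s(X)$ is the open ball in $\RR^{n+1}$, and $\BB_s=\BB_s(0)$.
\item $c,C$ are positive constants that may change from line to line, and $a\approx b$ means $cb\le a\le Cb$.
\item A \textit{minimizing boundary} is the support of the boundary of a nontrivial set that locally minimizes perimeter in all of $\RR^{n+1}$.
\item We pass to subsequences without comment.
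\end{itemize}
A minimizing boundary in a half-space is a hyperplane. So in Theorems \ref{Thm_Min} and \ref{Thm_Crit} we assume that $\bC$ is not flat, and hence $n\ge7$.

\subsection{Minimizing boundaries and Jacobi fields}
Minimizing boundaries through a fixed compact set form a compact class, and convergence is smooth, with multiplicity one, near regular points of the limit. For a minimizing boundary $T$, the set $\Reg T$ and the two sides of $T$ are connected \cite{BG72}. Two nested minimizing sets whose boundaries meet are equal \cite{Sim87}. A point at which $T$ is touched from one side by a $C^2$ hypersurface is regular.

Let $\rho(X)$ be the supremum of those $s$ for which $T\cap\BB_s(X)$ is smooth with $|A_T|\le1/s$, and put $\rho=0$ on $\Sing T$. This function is $1$-Lipschitz and is continuous under convergence of $T$. By compactness, every ball $\BB_s(X)$ with $X\in T$ contains a point of $T$ where $\rho\ge c(n)s$.

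For a positive Jacobi field $u$ on $\Reg T$ and $X\in T$, write $u_{X,s}:=\inf_{\BB_s(X)}u$. Since $u$ is superharmonic, the weak Harnack inequality (\cite{BG72}; see also \cite[Corollary 3.5]{Wan22}) gives
\begin{equation}\label{Equ_WH}
\Big(s^{-n}\int_{T\cap\BB_s(X)}u^p\Big)^{1/p}\le C(n,p)\,u_{X,s},\qquad 1\le p<\tfrac n{n-2},\quad s>0.
\end{equation}
In particular the infima over nearby balls of comparable radii are comparable. Together with the interior estimate on $\BB_t(X)$, \eqref{Equ_WH} yields
\begin{equation}\label{Equ_sup}
u(X)\le C(n)(s/t)^nu_{Y,s}\qquad\text{if }X\in\BB_{10s}(Y),\quad 0<t\le\min\{\rho(X),s\}.
\end{equation}
Finally, let $\zeta$ be a compactly supported Lipschitz function on a smooth properly embedded minimal hypersurface $S$. Since $\dv_S\big((Y-X)/|Y-X|^n\big)\ge0$, we have
\begin{equation}\label{Equ_Riesz}
|\zeta(X)|\le C(n)\int_S|\nabla\zeta|(Y)\,|X-Y|^{1-n}\,dY .
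\end{equation}
This kernel is also combined with weights built from $\phi$, for a different purpose, in \cite{Niu26}.

\subsection{One-sided minimizers}
Let $\cM(E)$ be the set of minimizing boundaries $M\subset E$ other than $\bC$, and let $\Omega:=\Int(E)\cap\SSp^n$. Each $M\in\cM(E)$ bounds a subset of $E$. By \cite{Sim87}, $M\subset\Int(E)$ and $M/R\to\bC$ as $R\to\infty$. Hence $M$ meets every ray through $\Omega$, and its part over a compact subset of $\Omega$ is compact.

For $x\in\bC$ and $s>0$, fix $o(x,s)\in\bC\cap\BB_s(x)$ with $\rho\ge c(n)s$, choosing $o(0,R)=R\,o(0,1)$. Put
\[
\eps_M(x,s):=\dist(o(x,s),M)/s,\qquad\eps_M(R):=\eps_M(0,R).
\]
Compactness, \cite{Sim87} and the classical Harnack inequality give the following principle.
\begin{itemize}
\item[(K)] If $\eps_M(x_i,s_i)\to0$ or $\dist(x_i,M)/s_i\to0$, then $(M-x_i)/s_i$ and $(\bC-x_i)/s_i$ converge to the same minimizing boundary $T$. The height of the first over the second, divided by $\eps_M(x_i,s_i)$, converges to a positive Jacobi field on $\Reg T$.
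\end{itemize}
The next lemma is a rough form of the separation estimates in \cite{CMS23}.

\begin{Lem}\label{Lem_height}
For $M\in\cM(E)$ there are $\alpha,A,R_0>0$ such that
\begin{enumerate}[(i)]
\item $\eps_M(tR)\le At^{-\alpha}\eps_M(R)$ for $t\ge1$ and $R\ge R_0$;
\item $|X|^{-A}\le\dist(X,\bC)/|X|\le|X|^{-\alpha}$ for $X\in M\setminus\BB_{R_0}$.
\end{enumerate}
\end{Lem}
\begin{proof}
By \eqref{Equ_WH}, the Jacobi field in (K) is at least $c(n)$ on $\BB_1$. Hence there are $\theta\in(0,1)$ and $\eps_0,C>0$ such that $\eps_M(x,s)\le\eps_0$ implies
\[
\eps_M(x,\theta s)\ge2\eps_M(x,s),\qquad C^{-1}\le\frac{\eps_M(x',s')}{\eps_M(x,s)}\le C\quad\text{for }|x'-x|\le s,\ \theta s\le s'\le s.
\]
Since $\eps_M(R)\to0$, this proves (i) and shows that $-\log\eps_M(R)\approx\log R$ for large $R$.

Let $X\in M$ with $R=|X|$ large, let $x\in\bC$ be nearest to $X$, and put $d=|X-x|$. Let $s=\theta^jR$, where $j$ is least with $\eps_M(x,s)>\eps_0$. Since $\eps_M(x,R)\approx\eps_M(R)$, we have $j\approx\log R$. So (ii) follows once $d\approx s$. By (K), $d\ge cs$. If $d/s\to\infty$ along a sequence, take $s'=\theta^iR\in[d,d/\theta)$. Then $\eps_M(x,s')\le2^{i+1-j}\eps_0\to0$, and (K) gives the contradiction $d/s'\to0$.
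\end{proof}

\subsection{Radial graphs and envelopes}
For a function $v$ on an open set $\Omega\subset\SSp^n$, put $W=\sqrt{1+|\nabla v|^2}$. The radial graph $\{e^{v(\omega)}\omega\}$ has area element $e^{nv}Wd\omega$, and on it $X\cdot\nu=e^v/W$. It is minimal, respectively a self-expander, exactly when
\begin{equation}\label{Equ_graph}
\dv\frac{\nabla v}W=\frac{g(v)}W,\qquad\text{where }g=n,\ \text{ respectively }\ g(v)=n+\tfrac12e^{2v}.
\end{equation}
Subsolutions satisfy $\ge$, and supersolutions $\le$. For two functions $v,\tilde v$ set
\[
Z:=\frac{\nabla\tilde v}{\tilde W}-\frac{\nabla v}W,\qquad a:=1-\frac{1+\nabla v\cdot\nabla\tilde v}{W\tilde W},\qquad b:=\frac1W-\frac1{\tilde W}.
\]
Here $1-a$ is the inner product of the unit normals of the two graphs in $\SSp^n\times\RR$. A direct computation gives the following identities, familiar from the theory of minimal graphs \cite{CK91}:
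\begin{equation}\label{Equ_Z}
Z\cdot\nabla\tilde v=\tilde Wa+b,\qquad Z\cdot\nabla v=-Wa+b,\qquad|b|\le\sqrt{2a}.
\end{equation}
For a closed set $\Sigma\subset\RR^{n+1}$ contained in the open cone over $\Omega$, define its \textbf{envelopes}
\[
v^-(\omega):=\inf\{t:e^t\omega\in\Sigma\},\qquad v^+(\omega):=\sup\{t:e^t\omega\in\Sigma\}.
\]
The function $v^-$ takes values in $(-\infty,+\infty]$, is bounded below, and has compact sublevel sets in $\Omega$. For $\Sigma\in\cM(E)$, both envelopes are finite and $v^+$ is upper semicontinuous.

\begin{Lem}\label{Lem_env}
Let $\Sigma$ be a smooth properly embedded self-expander or a member of $\cM(E)$, and let $\Omega'\subset\subset\Omega$. On $\Omega'$, $v^-$ is an increasing pointwise limit of Lipschitz weak supersolutions of \eqref{Equ_graph}. If $\Sigma\in\cM(E)$, then $v^+$ is a decreasing pointwise limit of Lipschitz weak subsolutions.
\end{Lem}
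\begin{proof}
We use the inf-convolution of viscosity theory,
\[
v_\eps(\omega):=\min_{X\in\Sigma}\Big(\log|X|+\eps^{-1}\big|\omega-X/|X|\big|^2\Big).
\]
These functions are semiconcave and increase to $v^-$ as $\eps\searrow0$. Suppose $v_\eps$ is twice differentiable at $\omega_0$, with minimizer $X_0$, and put $d=|\omega_0-X_0/|X_0||$. There is a rotation $O$ which takes $X_0/|X_0|$ to $\omega_0$ and moves no unit vector by more than $d$. Then $O\Sigma$ lies radially outside the graph of $v_\eps-d^2/\eps$ and touches it over $\omega_0$. The touching point is regular and $g$ is nondecreasing, so the supersolution inequality holds for $v_\eps$ at $\omega_0$.

Thus the inequality holds almost everywhere. Since the Hessian of $v_\eps$ is bounded above, mollification and Fatou's lemma give it weakly. For $v^+$, use the sup-convolution over the part of $\Sigma$ above a compact neighborhood of $\overline{\Omega'}$.
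\end{proof}

\subsection{Regular cones}\label{Subsec_reg}
Let $\bC_0\subset\RR^{n_0+1}$ be a nonflat regular minimizing hypercone. Let $\mu_1$ and $\psi_1>0$ be the first eigenvalue and eigenfunction of $-\Delta-|A|^2$ on its link. Then $\mu_1\le-(n_0-1)$, with equality only for quadratic cones \cite{Sms68,Per02}. Put
\[
\gamma^\pm:=-\frac{n_0-2}2\pm\sqrt{\frac{(n_0-2)^2}4+\mu_1},\qquad\beta:=\gamma^+-\gamma^- ,
\]
so that $\gamma^+<-1$ and $n_0+2\gamma^\pm=2\pm\beta$. By \cite{HS85}, outside a compact set a leaf $S_0$ is the graph over $\bC_0$ of
\begin{equation}\label{Equ_asym}
(c+o(1))\,r^\gamma\psi_1,\qquad r=|x|,\quad c>0,\quad\gamma\in\{\gamma^+,\gamma^-\},
\end{equation}
with a possible extra factor $\log r$ when $\beta=0$. By elliptic estimates this expansion may be differentiated. In particular $\phi$ has an expansion of the same form.

\section{Comparison Principle for Self-expanders}\label{Sec_Exp}
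The following argument is modeled on the weak maximum principle under Gaussian volume growth \cite{PRS05}.

\begin{Prop}\label{Prop_Exp}
Let $\Omega\subset\SSp^n$ be any open set, and let $v\in C^\infty(\Omega)$ solve \eqref{Equ_graph} with $g=n+e^{2v}/2$. Let $\Sigma$ be a smooth self-expander, properly embedded in $\RR^{n+1}$ and contained in the open cone over $\Omega$. Then $|X|\ge e^{v(X/|X|)}$ on $\Sigma$.
\end{Prop}
\begin{proof}
Put $r=e^{v^-}$ and $z=v-v^-$. For $R\ge\sqrt{2n}$ and $p\ge2R^2$, define a measure on the compact set $\{r\le R\}$ by
\[
dm=r^{n+2}e^{r^2/4+pz}\,W^{-1}d\omega .
\]
It is finite, because $z$ is bounded above on this set.

\smallskip\noindent\textbf{Claim.} If $s>0$, $0<R_1<R_2\le R$ and $\kappa^2=p(e^{2s}-1)/8$, then
\begin{equation}\label{Equ_decay}
m(z\ge s,\ r\le R_1)\le\big(e^{\kappa(R_2-R_1)/2}-1\big)^{-2}\,m(z\ge s,\ r\le R_2).
\end{equation}

Choose $\Omega'$ with $\{r\le R\}\subset\Omega'\subset\subset\Omega$. By Lemma \ref{Lem_env} and dominated convergence, it suffices to prove \eqref{Equ_decay} on $\Omega'$ with $v^-$ replaced by a Lipschitz supersolution $\tilde v$ that exceeds $\log R$ on $\partial\Omega'$. Writing $g=g(\tilde v)$, we then have
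\[
\dv Z\le-gb-\frac{r^2(e^{2z}-1)}{2W}.
\]
Test this with $G\chi(z)\eta(r)^2$. Here $G=r^ne^{r^2/4}$, so that $\nabla G=gG\nabla\tilde v$; the function $\chi\ge0$ satisfies $\chi'\ge p\chi$; and $\eta\ge0$ is nonincreasing and vanishes for $r\ge R_2$. By \eqref{Equ_Z},
\[
\int G\Big[\chi'\eta^2(W+\tilde W)a-g\chi\eta^2\tilde Wa-2\chi\eta\eta'r(\tilde Wa+b)+\chi\eta^2\frac{r^2(e^{2z}-1)}{2W}\Big]\le0 .
\]
Now $p\ge2g$, $\eta'\le0$, and $2\eta|\eta'|r|b|\le\frac p2\eta^2Wa+4r^2\eta'^2/(pW)$. Letting $\chi$ tend to $e^{pz}1_{\{z\ge s\}}$, we get
\[
\kappa^2\int_{z\ge s}\eta^2\,dm\le\int_{z\ge s}\eta'^2\,dm .
\]
The choice $\eta=(e^{\kappa(R_2-r)/2}-1)_+$ has $\eta'^2\le\kappa^2(\eta^2+1)/2$, and this proves the Claim.
\smallskip

We first show that $z$ is essentially bounded above. Take $R$ large and $p=2R^2$, and put $I_k=m(z\ge k,\ r\le(1-2^{-k})R)$. For $s=k$ and two consecutive radii, the exponent $\kappa(R_2-R_1)/2$ is at least $(e/2)^kR^2/16$. Also $m(z\le k+1)\le e^{(2k+3)R^2}$. So there is an absolute constant $k_0$ with
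\[
I_k\le e^{-(2k+5)R^2}\big(I_{k+1}+e^{(2k+3)R^2}\big),\qquad k\ge k_0 .
\]
Since $I_k=0$ for large $k$, downward induction gives $I_{k_0}\le e^{-R^2}$. On $\{z\ge0\}$ we have $dm\ge r^{n+2}W^{-1}d\omega$. Letting $R\to\infty$ therefore shows that $z<k_0$ almost everywhere.

Suppose that $s_*:=\operatorname{ess\,sup}z>0$. Apply \eqref{Equ_decay} with $s=s_*/2$, $p=KR^2$, $R_1=R/2$ and $R_2=R$, where $K$ is large. The set $\{z\ge s_*-1/K\}$ has positive measure, so for large $R$
\[
c(K)\,e^{ps_*-R^2}\le e^{-c(s_*)\sqrt KR^2}\,e^{ps_*+R^2}.
\]
This is false when $c(s_*)\sqrt K>2$ and $R\to\infty$. Hence $z\le0$ almost everywhere.

It follows that the open subset $\Sigma'=\{|X|<e^{v(X/|X|)}\}$ of $\Sigma$ has radial projection of measure zero. So the position vector is tangent to $\Sigma'$. Since $\Sigma$ is closed, $X\in\Sigma'$ would imply $tX\in\Sigma'$ for all $t\in(0,1]$, and then $0\in\Sigma$. Thus $\Sigma'=\emptyset$.
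\end{proof}

\section{Uniqueness Criterion for Minimizing Leaves}\label{Sec_Crit}
In this section $S$ is a leaf satisfying (RH) at every point of $\bC\cap\SSp^n$. It is the radial graph of a proper function $v$ on $\Omega$, and we identify $S$ with $\Omega$. Fix $M\in\cM(E)$ with envelopes $v^\pm$, and put
\[
w^\pm:=v^\pm-v,\qquad D_t:=\{|v-t|\le1\},\qquad|A|:=e^{-nt}\area(A)\quad\text{for }A\subset D_t\subset S.
\]
The next lemma is an estimate of De Giorgi--Stampacchia type.

\begin{Lem}\label{Lem_DG}
There is $\alpha>0$, and for each $\sigma\ge1$ a constant $C_\sigma$, such that the following holds for all large $t$. Let $\delta\in(0,1]$, and let $\Lambda$ be a Lipschitz function on $[t-1,t+1]$ with $\Lambda'\ge1/\sigma$ and $|\Lambda'-1|\le\sigma\delta$. Let $z$ be either $v^+-\Lambda(v)$ or $\Lambda(v)-v^-$. If $z\le\delta$ on $D_t$ and $z<0$ on $\{|v-t|=1\}$, then
\[
\max_{D_t}z\le C_\sigma\,\delta\,|\{z\ge0\}|^\alpha .
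\]
\end{Lem}
\begin{proof}
We treat $v^+$; for $v^-$, both $z$ and the inequality for $\dv Z$ change sign. By Lemma \ref{Lem_env} and Dini's argument, we may replace $v^+$ by a Lipschitz subsolution $\tilde v$, at the cost of assuming only $z\le2\delta$. Let $A_k=\{z>k\}\cap D_t$ for $k\ge0$.

Test $\dv Z\ge-nb$ with $(z-k)_+$. By \eqref{Equ_Z},
\[
\int_{A_k}(\tilde W+\Lambda'W)a\,d\omega\le\int_{A_k}\big(\Lambda'-1+n(z-k)\big)b\,d\omega\le C\delta\int_{A_k}\sqrt a\,d\omega .
\]
By the Cauchy--Schwarz inequality,
\[
\int_{A_k}(W+\tilde W)a\,d\omega\le C\delta^2\int_{A_k}\frac{d\omega}W,\qquad\int_{A_k}\sqrt a\,d\omega\le C\delta\int_{A_k}\frac{d\omega}W .
\]
The function $\tilde v-v$ is the restriction of $(\omega,s)\mapsto\tilde v(\omega)-s$ to the graph of $v$. The gradient of the latter function has length $\tilde W$ and is normal to the graph of $\tilde v$. Hence $|X||\nabla^Sz|\le\tilde W\sqrt{2a}+\sigma\delta$. Since $\tilde W/W=1+\tilde Wb$, we also have $\tilde W\sqrt{2a}/W\le\sqrt{2a}+2\tilde Wa$. Finally, $d\omega/W$ is $|X|^{-n-2}\phi^2$ times the area measure of $S$. Rescale by $e^{-t}$, and let $\mu$ be the probability measure on $D_t$ with density proportional to $\phi^2$. We have shown that
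\begin{equation}\label{Equ_Cacc}
\int_{A_k}|\nabla^Sz|\,d\mu\le C\delta\,\mu(A_k).
\end{equation}

By compactness of $\bC\cap\SSp^n$, there is $p>2$ with
\[
\int_{D_t\cap\BB_s(Y)}\phi^p\le Cs^n\phi(Y)^p
\]
for $Y\in D_t$ and $s$ below a fixed constant. Covering $D_t$ by boundedly many small balls and using \eqref{Equ_WH} extends this to all $s$. Taking $s=10$ gives $|A|\le C\mu(A)$. By H\"older's inequality, there is $\alpha>0$ with
\[
\int_A\frac{\phi(X)^2\,dX}{|X-Y|^{n-1}}\le C\phi(Y)^2\sum_{j\ge-3}2^{-j}\min\{1,2^{jn}|A|\}^{1-2/p}\le C\phi(Y)^2|A|^{2\alpha}.
\]
Combining this with \eqref{Equ_Riesz} and \eqref{Equ_Cacc}, we get
\[
I(k):=\int(z-k)_+\,d\mu\le C\delta|A_k|^{2\alpha}\mu(A_k)\le C\delta|A_0|^\alpha\mu(A_k)^{1+\alpha}.
\]
Since $I'(k)=-\mu(A_k)$, integration shows that $I$ vanishes for $k\ge C\delta|A_0|^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Crit}]
Put $m^+(t)=\max_{v\le t}w^+$ and $m^-(t)=\min_{v\le t}w^-$. If one of these is attained where $v<t$, then $M$ touches a dilate of $S$ locally from one side, and so equals it. We may therefore assume that both are attained on $\{v=t\}$. Let $D_t^d$ be the set of $\omega\in D_t$ with $\dist(\omega,\Sing\bC)\ge d$. Since $S/R\to\bC$,
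\begin{equation}\label{Equ_thin}
\lim_{d\to0}\ \limsup_{t\to\infty}|D_t\setminus D_t^d|=0 .
\end{equation}

\smallskip\noindent\textbf{Step 1.} \textit{The functions $w^\pm$ are bounded.}
Let $\omega\in D^d_t$ with $t$ large. By (K), $\dist(\omega,\bC)$ is comparable both to $\eps_S(e^t)$ and to $\eps_M(e^{v^\pm(\omega)})$, with constants depending on $d$. So by Lemma \ref{Lem_height}\,(i) there are numbers $\ell(t)$ with
\begin{equation}\label{Equ_ell}
|w^\pm-\ell(t)|\le C(d)\quad\text{on }D_t^d,\qquad t\ge t(d).
\end{equation}

Put $l(t)=t+m^-(t)$. Lemma \ref{Lem_height}\,(ii), applied to $M$ and $S$, gives $A\ge1$ with $m^+(t)\le At$ and $l(t)\ge t/A$ for large $t$. Since $l(t+1)-l(t)\le1$, the integers $t$ with $l(t+1)-l(t)\ge1/(2A)$ have lower density at least $1/(2A)$. Since $m^+$ is nondecreasing, those with $m^+(t+1)-m^+(t)>4A^2$ have upper density at most $1/(4A)$. Hence along some sequence $t\to\infty$,
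\[
m^+(t+1)\le m^+(t)+4A^2,\qquad l(t+1)\ge l(t)+\tfrac1{2A}.
\]
If Step 1 fails, then along a subsequence $m^+(t)-\ell(t)\to\infty$ or $\ell(t)-m^-(t)\to\infty$.

In the first case take $z=v^+-\Lambda(v)$ with
\[
\Lambda(s)=s+\max\{(t-s)/2,\ (4A^2+1)(s-t)\}+\text{const}.
\]
In the second case take $z=\Lambda(v)-v^-$ with
\[
\Lambda(s)=\min\{2(s-t),\ (s-t)/(4A)\}+\text{const}.
\]
In both cases the maximum of $z$ on $\{v=t\}$ exceeds its maximum on $\{|v-t|=1\}$ by at least $1/(4A)$. Choose the constant so that $\max_{D_t}z=1/(8A)$. On $\{z\ge0\}$ we have $w^+\ge m^+(t)-1$ in the first case, and $w^-\le m^-(t)+2$ in the second. So $|\{z\ge0\}|\to0$ by \eqref{Equ_thin} and \eqref{Equ_ell}. This contradicts Lemma \ref{Lem_DG} with $\delta=1$.

\smallskip\noindent\textbf{Step 2.} \textit{The numbers $c_-:=\inf w^-$ and $c_+:=\sup w^+$ are equal.}
Suppose $c_-<c_+$. Fix $d$ so that $C_4|D_t\setminus D^d_t|^\alpha\le1/2$ for large $t$, where $C_4$ is the constant of Lemma \ref{Lem_DG} for $\sigma=4$. Along a sequence $t\to\infty$, the heights of $e^{-t}M$ and $e^{c-t}S$ over $\bC$, divided by $\eps_S(e^t)$, converge to Jacobi fields $u$ and $u_c(x)=e^cu_0(e^{-c}x)$ on $\Reg\bC$. They satisfy $u_{c_-}\le u\le u_{c_+}$. If $u_{c_-}=u_{c_+}$, then $u_0(x)/|x|$ is periodic in $\log|x|$, contrary to Lemma \ref{Lem_height}\,(i). So by the strong maximum principle, $u<u_{c_+}$ everywhere or $u>u_{c_-}$ everywhere.

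In the first case there is $\delta\in(0,1/8)$ with $w^+<c_+-\delta$ on $D^d_t$ for all large $t$ in the sequence. Lemma \ref{Lem_DG}, applied to
\[
z=w^+-(c_+-\delta)-2\delta(v-t)^2,
\]
gives $m^+(t)\le c_+-\delta/2$. This contradicts $m^+(t)\to c_+$. In the second case use $z=c_-+\delta-2\delta(v-t)^2-w^-$ in the same way. Thus $c_-=c_+$, and $M=e^{c_+}S$.
\end{proof}

\begin{Cor}\label{Cor_slow}
Theorem \ref{Thm_Min}\,(1) holds if the exponent in \eqref{Equ_asym} satisfies $n_0+2\gamma>0$.
\end{Cor}
\begin{proof}
Choose $p>2$ with $n_0+p\gamma>0$, and let $Y=(x,y)$ lie on the leaf $S_0\times\RR^k$. For $s\le|x|/2$, \eqref{Equ_RH} follows at once from \eqref{Equ_asym}. For $s>|x|/2$ we have $\phi(x')\le C(|x'|/s)^\gamma\phi(x)$ when $|x'|\le3s$, and $\int_{S_0\cap\BB_{3s}}|x'|^{p\gamma}\le Cs^{n_0+p\gamma}$. So (RH) holds everywhere.
\end{proof}

\section{Reverse H\"older Inequality on Leaves}\label{Sec_RH}
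For a leaf $S$, $Y\in S$ and $s>0$, put
\[
\cN(Y,s):=s^{2-n}\,\phi_{Y,s}^{-2}\int_{S\cap\BB_s(Y)}\frac{\phi^2}{\rho^2}.
\]

\begin{Lem}\label{Lem_N}
\begin{enumerate}[(i)]
\item If $\cN(Y,2s)\le K$, then the inequality in \eqref{Equ_RH} holds on $\BB_s(Y)$ with $p=2n/(n-2)$ and $C=C(n,K)$.
\item If $\cN\le K$ for all $Y$ and $s$, then for compactly supported Lipschitz functions $\zeta$ on $S$,
\begin{equation}\label{Equ_Hardy}
\int\frac{\zeta^2}{\rho^2}\le C(n,K)\int|\nabla\zeta|^2-|A|^2\zeta^2 .
\end{equation}
\end{enumerate}
\end{Lem}
\begin{proof}
(i) Let $X\in S\cap\BB_s(Y)$. If $\rho(X)>s$, then $\phi(X)\le C\phi_{Y,s}$ by \eqref{Equ_sup}. Otherwise, integrating over $\BB_{\rho(X)/2}(X)$ gives $\phi(X)^2\rho(X)^{n-2}\le Cs^{n-2}\phi_{Y,s}^2$. Hence $\phi^p\le C\phi_{Y,s}^{p-2}s^2\phi^2/\rho^2$ at $X$. Now integrate.

(ii) Use \eqref{Equ_sup} on $\BB_{\rho(Y)/2}(Y)$ and the hypothesis on the dyadic shells outside it. This gives
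\[
\int_S\frac{\phi^2}{\rho^2}(X)\,|X-Y|^{1-n}dX\le C\frac{\phi(Y)^2}{\rho(Y)}.
\]
Write $\zeta=\eta\phi$ and apply \eqref{Equ_Riesz} to $\eta^2$. We get $\int\eta^2\phi^2/\rho^2\le C\int|\eta||\nabla\eta|\phi^2/\rho$, and hence $\int\eta^2\phi^2/\rho^2\le C\int|\nabla\eta|^2\phi^2$. Since $\phi$ is a Jacobi field, this is \eqref{Equ_Hardy}.
\end{proof}

\begin{Prop}\label{Prop_strict}
Let $S$ be a leaf for $\bC$.
\begin{enumerate}[(i)]
\item If $\bC$ is strict at $z$, then $\cN(Y,s)$ is bounded for $Y/|Y|$ near $z$ and $s/|Y|$ small. In particular (RH) holds at $z$.
\item If $\bC$ is strict at every point of $\bC\cap\SSp^n$, and is itself strictly stable and strictly minimizing, then $\cN$ is bounded on $S\times(0,\infty)$.
\end{enumerate}
\end{Prop}
\begin{proof}
We use induction on $n$.

(i) Let $\bK\times\RR^k$ be one of the limits in Definition \ref{Def_strict}. It is invariant under translation along $z$, so $k\ge1$. Its blow-ups are again such limits, so $\bK$ is strict at every point of its link. By induction, $\cN$ is bounded on a leaf $S_\bK$ on either side of $\bK$, and hence on $S_\bK\times\RR^k$. By Lemma \ref{Lem_N} and Theorem \ref{Thm_Crit}, the minimizing boundaries on that side of $\bK\times\RR^k$ are the cone itself and the dilates of $S_\bK\times\RR^k$. Call these, and hyperplanes, the \textit{models}. Inequality \eqref{Equ_Hardy} is scale invariant and passes to limits, and the list of cones is finite. So \eqref{Equ_Hardy} holds on the regular part of every model, with one constant.

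\smallskip\noindent\textbf{Claim.} There is $K_1$ such that, if $T\ni0$ is congruent to a model and $u$ is a positive Jacobi field on $\Reg T$ with $\int_{\BB_3}u^2/\rho^2<\infty$, then $\int_{\BB_{3/2}}u^2/\rho^2\le K_1u_{0,1}^2$.
\smallskip

Let $d=(2-|X|)_+$. By the finiteness assumption, a cutoff in $\rho$ allows us to take $\zeta=d^{n+1}u$ in \eqref{Equ_Hardy}. This gives
\[
\int d^{2n+2}\frac{u^2}{\rho^2}\le C\int d^{2n}u^2 .
\]
For a small fixed $\delta$, the part of the right side over $\{\rho<\delta d\}$ is absorbed by the left side. On the rest, $d^nu\le Cu_{0,1}$ by \eqref{Equ_sup}. The Claim follows.

Fix $K_0$ much larger than $K_1$. Suppose $\cN(Y_i,s_i)>K_0$, with $Y_i/|Y_i|\to z$ and $s_i/|Y_i|\to0$. If $\cN(Y,s)>K_0$ for some $Y\in\BB_{10s_i}(Y_i)$ and $s\le s_i/2$, replace $(Y_i,s_i)$ by $(Y,s)$, and repeat. The center moves by at most $20s_i$ in total, and the process stops because $S$ is smooth. So we may assume that no such $(Y,s)$ exists.

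The surfaces $(S-Y_i)/s_i$ converge to a model $T$, up to congruence. This is clear if $\dist(Y_i,\bC)/s_i$ is bounded. Otherwise the limit at scale $\dist(Y_i,\bC)$ is a smooth model, and $T$ is a hyperplane. Rescale so that $Y_i=0$ and $s_i=1$, and normalize $\phi_{0,1}=1$. Then $\phi$ converges to a positive Jacobi field $u$ on $\Reg T$, with $u_{0,1}\le C(n)$ by \eqref{Equ_WH}. By covering, $\int_{\BB_5}\phi^2/\rho^2\le CK_0$.

For small $t$, cover $\{\rho<t\}\cap\BB_3$ by balls $\BB_{2t}(X_l)$ centered in this set, with the $\BB_t(X_l)$ disjoint. Each $\BB_t(X_l)$ contains a set of area at least $ct^n$ on which $ct<\rho<2t$. Therefore
\[
\int_{\BB_3\cap\{\rho<t\}}\frac{\phi^2}{\rho^2}\le CK_0\sum_lt^{n-2}\phi_{X_l,2t}^2\le CK_0\int_{\BB_5\cap\{ct<\rho<2t\}}\frac{\phi^2}{\rho^2}.
\]
The left side is monotone in $t$. Summing over disjoint layers bounds it by $CK_0^2/|\log t|$, uniformly in $i$. So the integrals converge, and the Claim gives $K_0\le C(n)K_1$. This contradicts the choice of $K_0$.

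(ii) For large $j$ put $a_j=2^{j(n-2)}\inf_{S\cap\BB_{2^j}}\phi^2$. By \eqref{Equ_WH}, $a_{j+1}\approx a_j$. Note that $\rho\le C|X|$, because $\bC$ is not flat. So by (i) and \eqref{Equ_WH},
\[
a_j\approx\int_{S\cap\BB_{2^j}\setminus\BB_{2^{j-1}}}\frac{\phi^2}{|X|^2}\approx\int_{S\cap\BB_{2^j}\setminus\BB_{2^{j-1}}}\frac{\phi^2}{\rho^2}.
\]
It suffices to prove $\sum_{i\le j}a_i\le Ca_j$.

A normalized blow-down $u$ of $\phi$ has $u/\rho$ locally in $L^2$ away from the origin. Hence strict stability gives $\int\eta^2u^2/|X|^2\le C\int u^2|\nabla\eta|^2$ for cutoffs $\eta$ supported in an annulus. Thus for each $J$ and all $j\ge j(J)$,
\[
\sum_{|i|<J}a_{j+i}\le C(a_{j-J}+a_{j+J}),
\]
with $C$ independent of $J$. The sums on the left therefore grow geometrically in $J$. So for one fixed $J$ we have $a_{j-J}+a_{j+J}\ge4a_j$ for all large $j$. Consequently the ratios $a_{(l+1)J}/a_{lJ}$ are either eventually at least $3$, or eventually at most $1/3$. In the first case we are done.

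In the second case $\int_\Omega e^{nv}W^{-1}d\omega=\int_S\phi^2/|X|^2<\infty$. Let $\tilde v=\Lambda(v)$, where $\Lambda(s)=s$ for $s\le t$ and $\Lambda(s)=t+1-e^{t-s}$ for $s\ge t$. The radial graph of $\tilde v$ avoids a fixed ball about the origin. It has the same boundary as $\bC\cap\BB_R$, where $R=e^{t+1}$. By \eqref{Equ_graph}, $ne^{n\tilde v}\tilde W(1-a)=\dv(e^{n\tilde v}\nabla v/W)$. Comparing with the same identity for $\tilde v=v$, we find that
\[
\int_{v<s}e^{n\tilde v}\tilde W(1-a)\,d\omega=e^{n(\Lambda(s)-s)}\area(S\cap\BB_{e^s})\longrightarrow\area(\bC\cap\BB_R)\quad\text{as }s\to\infty.
\]
Since $\nabla\tilde v=\Lambda'\nabla v$ with $0<\Lambda'\le1$, we have $a\le\tilde W^{-2}$ and $\tilde W\ge\Lambda'W$. So the area of the graph exceeds that of $\bC\cap\BB_R$ by
\[
\int_\Omega e^{n\tilde v}\tilde Wa\,d\omega\le e^n\int_{v>t}\frac{e^{nv}}W\,d\omega .
\]
This tends to $0$ as $t\to\infty$, contradicting strict minimality.
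\end{proof}

Along a singular ray, a small spectral gap can replace strictness.

\begin{Prop}\label{Prop_ray}
Suppose that a tangent cone of $\bC$ at $z\in\SSp^n$ is $\bC_0\times\RR$, where $\bC_0$ is regular and nonflat with $\beta<1$. Then every leaf satisfies (RH) at $z$.
\end{Prop}
\begin{proof}
Use coordinates $(x,y)\in\RR^{n_0+1}\times\RR$ with $z=(0,1)$, and let $r=|x|$. By \cite{Sim83}, applied to the link, the tangent cone at $z$ is unique. Rescale $S$ about points $(0,y_i)$, $y_i>0$, at scales $o(y_i)$. By Corollary \ref{Cor_slow}, a nonempty limit is $\bC_0\times\RR$ or a leaf, and it is the cone if it meets the axis. In particular $\rho\ge cr$ on $S$ in a conical neighborhood of $z$.

Fix $0<\delta<(1-\beta)/4$, and put $e=n_0+\gamma^--2\delta$. Then $2e-n=1-\beta-4\delta>0$. A \textit{cell} of size $s$ is a set $Q=\{r<s,\ y_0\le y<y_0+s\}$.

\smallskip\noindent\textbf{Claim.} There are large integers $1/\tau$ and $L$ such that, if $s\le y_0/L$ and $S\cap Q$ contains a point with $r<s/L$, then
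\[
\int_{S\cap Q\cap\{r<\tau s\}}\phi\le\tau^e\int_{S\cap Q}\phi .
\]

Let $u$ be any positive Jacobi field on $\Reg(\bC_0\times\RR)$, with integral $1$ over the unit cell with $y_0=0$. Put $\zeta=(4-y^2)_+^4$, so that $\zeta''\ge-C\zeta$, and let
\[
V(r)=r^{-\gamma^+}\iint u(r\theta,y)\psi_1(\theta)\zeta(y)\,d\theta\,dy .
\]
Then $(r^{1+\beta}V')'\le Cr^{1+\beta}V$, and $V(1)+|V'(1)|\le C$ by the Harnack inequality. With $F(r)=1+\int_r^1t^{1+\beta}V\,dt$, two integrations give $V\le Cr^{-\beta-\delta}F$. So $-F'\le CF$, and $F$ is bounded. Hence the integral of $u$ over the part of the cell where $r<\tau$ is at most $C\tau^{e+\delta}$. Fix $\tau$ with $C\tau^\delta<1$. The Claim now follows by letting $L\to\infty$ in a contradiction argument; the integrals converge by \eqref{Equ_WH} with an exponent greater than $1$.
\smallskip

Let $Y\in S$ have direction close to $z$, and let $s/|Y|$ be small. If $s\le r(Y)/2$, then \eqref{Equ_RH} follows from \eqref{Equ_sup}. Otherwise $\BB_{4s}(Y)$ lies in one cell of size $8s$. Normalize $s=1$ and $\phi_{Y,1}=1$. The part of a cell where $r$ is less than $\tau$ times its size is a disjoint union of smaller cells. Apply the Claim repeatedly to those cells that meet $S\cap\{r\le2t\}$, until their size is comparable to $Lt$. This gives
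\[
\int_{S\cap\BB_4(Y)\cap\{r\le2t\}}\phi\le Ct^e .
\]
Since $\rho\ge cr$, it follows that $\phi\le Ct^{e-n}$ on $S\cap\BB_1(Y)\cap\{t/2<r\le t\}$. The integral of $\phi^p$ over this layer is thus at most $Ct^{pe-n(p-1)}$. The exponent is positive for $p$ slightly greater than $2$, and we sum over dyadic $t$.
\end{proof}

\section{Cylinders with Rapidly Decaying Leaves}\label{Sec_Fast}
In this section $\bC=\bC_0\times\RR^k$ with $k\ge1$, $S=S_0\times\RR^k$, and $n_0+2\gamma\le0$. Thus $\gamma=\gamma^-$, $\beta\ge2$, and $q:=1-\gamma>\beta+2$. Write $X=(x,y)$ and $r=|x|$, and call $\{x=0\}$ the \textit{axis}.

Let $f$ be the continuous function on $E$ which equals $\lambda$ on $\lambda S$ and $0$ on $\bC$, and let $h=\log f$. Let $\xi$ be the unit normal field of the leaves $\lambda S$ with $\phi:=X\cdot\xi>0$, so that $\nabla h=\xi/\phi$. Denote by $\nabla^S$ and $\Delta_S$ the derivatives along these leaves, and put
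\[
\cL:=\Delta_S+2\nabla^S\log\phi\cdot\nabla^S,\qquad\kappa:=-x\cdot\nabla^S\log\phi,\qquad\text{so that}\quad\cL r^2=2n_0-4\kappa .
\]
By \eqref{Equ_asym},
\begin{equation}\label{Equ_bounds}
f\le Cr,\qquad\phi\le Cf^qr^{\gamma}\le Cf,\qquad|\nabla^S\log\phi|+|\nabla^S\xi|\le\frac Cr,\qquad1+\kappa\to q\ \text{ as }\frac rf\to\infty.
\end{equation}
We need two correctors, in the spirit of the perturbed test function method \cite{Eva89}. They are constructed in Appendix \ref{Sec_App}.

\begin{Lem}\label{Lem_corr}
There are smooth positive functions of $x$ on $\Int(E)$ as follows.
\begin{enumerate}[(i)]
\item For each $\eps>0$, a $2$-homogeneous $\chi\ge r^2$, equal to $r^2$ where $r/f$ is large, with $\cL\chi\le\eps$.
\item A $(\beta+1)$-homogeneous $\chi_1$, equal to $r^{\beta+1}$ where $r/f$ is large, with $\cL\chi_1\ge cr^{\beta-1}$.
\end{enumerate}
\end{Lem}

\begin{Lem}\label{Lem_eq}
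On the regular part of any $M\in\cM(E)$,
\begin{equation}\label{Equ_h}
|\Delta_Mh+2\nabla^S\log\phi\cdot\nabla^Mh|\le C|\nabla^Mh|^2 .
\end{equation}
Let $\Phi$ be an ambient $C^2$ function. If $(h-\Phi)|_M$ has a local minimum (sign $+$) or maximum (sign $-$) at a point where $\phi|\nabla\Phi|\le1/2$, then at that point
\begin{equation}\label{Equ_touch}
\pm\big(\cL\Phi+(1+\kappa)|\nabla^S\Phi|^2\big)\le C\phi|\nabla\Phi|\big(|D^2\Phi|+|\nabla\Phi|^2+|\nabla_x\Phi|/r\big).
\end{equation}
The constants depend only on $S$.
\end{Lem}
\begin{proof}
Write $\nu_M=(\cos\vartheta)\xi+\tau$ with $\tau\perp\xi$ and $\cos\vartheta\ge0$. Then $|\tau|=\phi|\nabla^Mh|$. We have $\dv\xi=0$ and $\nabla_\xi\xi=-\nabla^S\log\phi$, and homogeneity gives $\xi\cdot\nabla\phi=1+\kappa$. Expanding $\Delta_Mh=\dv_M(\xi/\phi)$, we find
\[
\Delta_Mh+2\nabla^S\log\phi\cdot\nabla^Mh+(1+\kappa)|\nabla^Mh|^2=-\phi^{-1}\,\nabla_\tau\xi\cdot\tau .
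\]
With \eqref{Equ_bounds}, this gives \eqref{Equ_h}.

At the extremum, $M$ is touched by a smooth level set of $h-\Phi$, so it is regular there. We have $\nabla^Mh=\nabla^M\Phi$, so $|\tau|\le\phi|\nabla\Phi|$. Projecting this equality onto the leaf gives $\tau=-\phi\nabla^S\Phi/(\cos\vartheta-\phi\,\nu_M\cdot\nabla\Phi)$. Hence the $x$-component of $\tau$ has length at most $3\phi|\nabla_x\Phi|$. Only this component enters $\nabla_\tau\xi\cdot\tau$ and $\tau\cdot\nabla^S\log\phi$. Finally $\pm\Delta_M(h-\Phi)\ge0$ and $|\Delta_M\Phi-\Delta_S\Phi|\le C|\tau||D^2\Phi|$. Inserting these facts in the identity above proves \eqref{Equ_touch}.
\end{proof}

Fix $M\in\cM(E)$. For $R_i\to\infty$ put $M_i=M/R_i$, and note that $f\to0$ uniformly on bounded parts of $M_i$. The next lemma uses the doubling of variables of Ishii and Lions \cite{IL90}.

\begin{Lem}\label{Lem_two}
There is $N\ge\sup(1+\kappa)$ with the following property. Let $Y$ lie on the axis, and suppose that $(f(X)/f(X'))^N\le K_i$ for all $X,X'\in M_i\cap\overline{\BB_1(Y)}$. If $X_i,X_i'\in M_i$ tend to $Y$, then
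\[
\limsup_{i\to\infty}\,K_i^{-1}\big[(f(X_i)/f(X_i'))^N-1\big]\le0 .
\]
\end{Lem}
\begin{proof}
Assume $Y=0$. Take $\chi$ from Lemma \ref{Lem_corr} with $\eps=1/4$. For $\eta>0$ put
\[
Q=|y-y'|^2+\chi(x)+\chi(x'),\qquad B=\eta+K_i^{-1}+AQ^{1/8}+|X|^2+|X'|^2 .
\]
Note that $|\nabla Q|\le C\sqrt Q$ and $|D^2Q|\le C$. The constants $A$ and $N$ will depend only on $S$ and $\chi$. It suffices to show that, for large $i$, $(f(X)/f(X'))^N\le K_iB$ on $(M_i\cap\overline{\BB_1})^2$.

Suppose not. Then $Nh(X)-Nh(X')-\log B$ attains its maximum at a point where $B<1$ and $(f(X)/f(X'))^N>1+\eta$. Since $B<1$, both points lie in the open ball.

\textit{Case 1: $Q/f(X)^2$ stays bounded.} Translate by $-(0,y)$ and dilate by $1/f(X)$. On bounded sets of the new picture, the oscillation of $\log B$ tends to $0$. So $M_i$ converges to a minimizing boundary which lies in $\{f\le1\}$ and touches $S$. It must equal $S$. But it contains the limit of $X'$, where $f<1$. This is a contradiction.

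\textit{Case 2: $f(X)^2/Q\to0$.} Since $AQ^{1/8}<1$, we have $|\nabla\log B|\le C(\eta)Q^{-1/2}$. So $\phi|\nabla\log B|\to0$ at both points. They are therefore regular, and their tangent planes are within $o(1)$ of those of the leaves.

Let $O$ be either the identity of $\RR^k$ or the reflection reversing $y-y'$. Choose an orthonormal basis $\{e_j,\epsilon_l\}$ of $T_XM_i$ such that, up to $o(1)$, the $e_j$ span the $x$-directions of the leaf and the $\epsilon_l$ form the standard basis of $\RR^k$. Choose $\{e_j',\epsilon'_l\}$ at $X'$ in the same way, except that $\epsilon_l'$ is within $o(1)$ of the image of the $l$-th standard vector under $O$. With $V$ running over the vectors $(e_j,0)$, $(0,e_j')$ and $(\epsilon_l,\epsilon_l')$, define
\[
\cG F=\sum_VD^2F(V,V)+2\nabla^S\log\phi(X)\cdot\nabla_XF+2\nabla^S\log\phi(X')\cdot\nabla_{X'}F,\qquad\Gamma(F)=\sum_V(D_VF)^2 .
\]
Sum the second derivative test over $V$. The second fundamental form terms cancel because $M_i$ is minimal. Then use \eqref{Equ_h}, the first derivative test, and the resulting bound $|\tau|\le\phi|\nabla B|/(NB)$ at both points. We obtain
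\begin{equation}\label{Equ_two}
-\frac CN\frac{|\nabla B|^2}{B^2}\le\cG\log B=\frac{\cG B}B-\frac{\Gamma(B)}{B^2}.
\end{equation}

Put $D=|y-y'|^2$, and note that $|\nabla^S\chi|^2=4\chi+O(f^2)=4\chi+o(Q)$ at both points. If $D\le2Q/3$, take $O$ to be the identity. Then
\[
\cG Q\le\tfrac12+o(1),\qquad\Gamma(Q)=4(Q-D)+o(Q)\ge(\tfrac43-o(1))Q .
\]
If $D>2Q/3$, take the reflection. Then
\[
\cG Q\le8+\tfrac12+o(1),\qquad\Gamma(Q)=4Q+12D+o(Q)\ge(12-o(1))Q .
\]
In either case $\cG Q^{1/8}=\frac18Q^{-7/8}\big(\cG Q-\frac78\Gamma(Q)/Q\big)\le-\frac1{16}Q^{-7/8}$. Since $Q<A^{-8}$, for large $A$ the term $AQ^{1/8}$ dominates both $\cG B$ and $\nabla B$. Hence $\cG B<0$ and $\Gamma(B)\ge c|\nabla B|^2$. For large $N$ this contradicts \eqref{Equ_two}.
\end{proof}

\begin{Prop}\label{Prop_fast}
Theorem \ref{Thm_Min}\,(1) holds if $k\ge1$ and $n_0+2\gamma\le0$.
\end{Prop}
\begin{proof}
We show that $f$ is constant on $M$. Let $\overline f(R)$ and $\underline f(R)$ be its maximum and minimum on $M\cap\overline{\BB_R}$. Since $f\ge c\dist(\cdot,\bC)$, Lemma \ref{Lem_height} gives $R^{-C}\le\underline f\le\overline f\le CR$ for large $R$.

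\smallskip\noindent\textbf{Step 1.} \textit{Choice of scales.}
Let $\sigma_0=\liminf_{R\to\infty}q\log\overline f(R)/\log R$. Choose $\sigma>\sigma_0$, with $\sigma<\beta$ if $\sigma_0<\beta$. For small $\eps>0$, the nondecreasing function $F=\overline f{}^{\,q}\underline f^{-\eps}$ satisfies $\liminf\log F/\log R<\sigma$. So there are $R_i\to\infty$ with
\[
F(tR_i)\le2t^\sigma F(R_i)\qquad\text{for }1\le t\le i .
\]
Indeed, if for some $i$ this failed at all large $R$, iteration would give $F(R)\ge cR^\sigma$. Both factors of $F$ are nondecreasing, so each obeys the same inequality.

We take half-relaxed limits as in \cite{BP87}. The hypographs of $h-\log(\overline f(R_i)/R_i)$ on $M_i$ converge, as closed sets, to the hypograph of an upper semicontinuous function $H^*:\bC\to[-\infty,\infty)$. The epigraphs of $h-\log(\underline f(R_i)/R_i)$ converge to the epigraph of a lower semicontinuous function $H_*:\bC\to(-\infty,\infty]$. Every value of $H^*$ or $H_*$ is attained as a limit along a full sequence $X_i\in M_i$. Moreover
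\[
e^{qH^*}\le2\max\{1,|X|\}^\sigma,\qquad\max_{\overline{\BB_1}}H^*\ge0\ge\min_{\overline{\BB_1}}H_* .
\]
By \eqref{Equ_asym}, away from the axis the height of $M_i$ over $\bC$ is $(c+o(1))f^qr^\gamma\psi_1$. So by (K), $e^{qH^*}$ is either zero on $\Reg\bC$ or a positive solution of $\cL_0U=0$ there. Here $\cL_0$ is the Jacobi operator conjugated by $r^\gamma\psi_1$. Likewise $e^{qH_*}$ is either $+\infty$ on $\Reg\bC$ or a positive solution. On functions of $(r,y)$,
\[
\cL_0=\partial_r^2+\frac{1-\beta}r\partial_r+\Delta_y .
\]

\smallskip\noindent\textbf{Step 2.} \textit{On the axis, $e^{NH^*}$ is subharmonic, and $H_*$ is superharmonic and not identically $+\infty$.}
The test functions $\Phi$ below have bounded first and second derivatives and satisfy $|\nabla_x\Phi|\le Cr$. So the right side of \eqref{Equ_touch} tends to $0$.

Suppose that, on the axis, $e^{NH^*}-G$ has a strict local maximum $0$ at $y_0$, where $G$ is smooth and $\Delta G(y_0)<0$. Then $G(y_0)>0$, since otherwise $G$ has a local minimum there. Fix a small ball about $(0,y_0)$, then $K$ large, and then $\chi$ with $K\eps$ small. The function $(R_if/\overline f(R_i))^N-G-K\chi$ on $M_i$ has a local maximum $c_i\ge-o(1)$ inside this ball. Apply \eqref{Equ_touch} with $\Phi=N^{-1}\log(G+K\chi+c_i)$. Since $N\ge1+\kappa$, we get $\Delta G+K\eps\ge-o(1)$, a contradiction.

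Suppose next that, on the axis, $H_*-G$ has a finite strict local minimum at $y_0$, with $\Delta G(y_0)>0$. Choose the ball, $K$ and $\chi$ in the same order, and put
\[
\Phi=G+\tfrac14|\nabla G|^2r^2-K\chi .
\]
Then $h-\Phi$ has a local minimum on $M_i$ inside the ball. Since $\cL r^2=2n_0-4\kappa$, the terms $\kappa|\nabla G|^2$ in \eqref{Equ_touch} cancel. What remains is
\[
\Delta G+\big(1+\tfrac{n_0}2\big)|\nabla G|^2+(1+\kappa)|\nabla^S_x\Phi|^2\le K\eps+C(G)r^2+o(1).
\]
The third term is at least $-o(1)$, because $1+\kappa<0$ forces $r\le Cf\to0$. This is again a contradiction.

Finally suppose $H_*\equiv+\infty$ on the axis. Then $U=e^{qH_*}$ is a finite positive solution on $\Reg\bC$ which tends to $+\infty$ at the axis. For small $r_0$ we have $\cL_0(1-|y|^2-r/r_0)\ge0$ on $\{r<r_0\}$. The maximum principle gives $U\ge L(1-|y|^2-r/r_0)$ for every $L>0$, which is absurd.

\smallskip\noindent\textbf{Step 3.} \textit{$H^*$ is not identically $-\infty$ on the axis.}
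Otherwise $U=e^{qH^*}$ is a positive solution on $\Reg\bC$ which tends to $0$ at the axis.

Suppose first that $\sigma_0<\beta$. The Poisson integral \cite{CS07}
\[
\Pi(r,y)=\int_{|y'|>1/2}\frac{r^\beta\,dy'}{(r^2+|y-y'|^2)^{(k+\beta)/2}}
\]
solves $\cL_0\Pi=0$. It is at least $c$ on $\partial\BB_1$ and at most $Cr^\beta$ on $\BB_{1/4}$. By the maximum principle on $\BB_t$, $U(X)\le Ct^\sigma\Pi(X/t)$. Since $\sigma<\beta$, letting $t\to\infty$ gives $U=0$, a contradiction.

Now suppose $\sigma_0\ge\beta$. Put $\lambda=\underline f(R_i)/R_i\le C/R_i$, so that $f\ge c\lambda$ on $M_i\cap\BB_3$. For a large constant $K$, put
\[
\zeta=(4-|y|^2)_+^{2\beta},\qquad\Upsilon=K\lambda^{1-\beta}\chi_1,\qquad B=\zeta(1+\Upsilon).
\]
Below, $c$ and $C$ do not depend on $K$. The maximum of $\lambda^qB/f^q$ over $M_i\cap\{r\le1,|y|\le2\}$ is at least $1$, as one sees at a point of $\overline{\BB_1}$ where $f=\lambda$. On this set $\lambda^qB\le C_KR_i^{\beta-1-q}$. Since $U>0$ and $\sigma_0\ge\beta$, we have $f^q\ge R_i^{\beta-1/2-q}$ where $r$ is bounded below. So the maximum is attained at points with $r\to0$ and $|y|<2$. At these points $h-\Phi$ has a local minimum, where $\Phi=q^{-1}\log B$, and
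\[
c\lambda^q\le f^q\le\lambda^qB,\qquad r\ge c\lambda .
\]
It follows that $\zeta\ge c\lambda^{\beta-1}/K$, and so $|\nabla\log\zeta|\le C_K\lambda^{-1/2}$. Since $\gamma+\beta+1=\gamma^++1<0$, we also have $\phi\le C\lambda^qr^\gamma(1+\Upsilon)\le C_K\lambda$. Hence
\begin{equation}\label{Equ_small}
\phi|\nabla\Phi|\le o(1)+C(f/r)^q\,\Upsilon/(1+\Upsilon).
\end{equation}
Let $J=1+|\nabla\log\zeta|^2+r^{-2}\Upsilon/(1+\Upsilon)$. Since $\Upsilon\ge cKr^2$ and $r\to0$, we have $J\ge cK$. Moreover
\[
\cL\Phi+q|\nabla^S\Phi|^2=\frac{\cL B}{qB}\ge cJ-C,\qquad|D^2\Phi|+|\nabla\Phi|^2+|\nabla_x\Phi|/r\le CJ .
\]
So whenever $\phi|\nabla\Phi|\le1/2$, \eqref{Equ_touch} gives
\begin{equation}\label{Equ_J}
cJ-C\le|1+\kappa-q|\,|\nabla\Phi|^2+C\phi|\nabla\Phi|\,J .
\end{equation}
Fix a large $L$, independent of $K$. If $r/f\ge L$, then by \eqref{Equ_bounds} and \eqref{Equ_small} the right side of \eqref{Equ_J} is at most $cJ/2$. So $J\le C$. If $r/f\le L$, then
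\[
(r/\lambda)^q\le C\big(1+K\lambda^2(r/\lambda)^{\beta+1}\big).
\]
As $q>\beta+1$, this forces $r\le C\lambda$. Then $\Upsilon\to0$, $\Upsilon/r\to0$ and $\zeta\ge c$. Thus $|\nabla\Phi|\le C$ and $\phi|\nabla\Phi|\to0$, and again $J\le C$. For large $K$, both cases contradict $J\ge cK$.

\smallskip\noindent\textbf{Step 4.} \textit{Conclusion.}
By Steps 2 and 3, $H_*$ is finite almost everywhere on the axis, and $H^*$ is finite on a subset of positive measure. Choose $Y$ on the axis where both are finite. By Step 1, Lemma \ref{Lem_two} applies with $K_i=C(\overline f(R_i)/\underline f(R_i))^N$. On the other hand, there are $X_i,X_i'\to Y$ with $(f(X_i)/f(X_i'))^N\ge cK_i$. Therefore $K_i$ is bounded, so $f$ lies between two positive constants on $M$.

Now apply Lemma \ref{Lem_two} with $Y=0$ and $K_i$ constant, to the points $X/R_i$ and $X'/R_i$ for fixed $X,X'\in M$. It gives $f(X)\le f(X')$. So $f$ is constant on $M$.
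\end{proof}

\section{Proof of the Main Theorems}\label{Sec_Pf}
\begin{proof}[Proof of Theorem \ref{Thm_Min}]
Case (3) follows from Proposition \ref{Prop_strict}\,(i) and Theorem \ref{Thm_Crit}. A cone is strict at each of its regular points, so this includes all regular cones. Case (1) with $k\ge1$ follows from Corollary \ref{Cor_slow} and Proposition \ref{Prop_fast}.

For (2) it remains to consider $n=8$. Let $z\in\Sing\bC\cap\SSp^8$. By dimension reduction, a tangent cone at $z$ is $\bC_0\times\RR$ with $\bC_0\subset\RR^8$ regular. By \cite{Sim83} it is unique. So every limit in Definition \ref{Def_strict} is a hyperplane or a translate of $\bC_0\times\RR$.

If $\bC_0$ is quadratic, then it is strictly stable, since $\beta=1$, and it is strictly minimizing \cite{Lin87,Law91}. In this case Proposition \ref{Prop_strict}\,(i) gives (RH) at $z$. Otherwise $\mu_1<-6$, so $\beta=2\sqrt{25/4+\mu_1}<1$, and Proposition \ref{Prop_ray} gives (RH) at $z$. Theorem \ref{Thm_Crit} now applies.
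\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm_Exp}]
Let $\{D(t)\}_{t\ge0}$ be the level set flow of $\RR^{n+1}\setminus\Int(E)$. By \cite[Theorem 5.3]{Wan22}, $S=\partial D(1)$ is a smooth self-expander asymptotic to $\partial E$. It is the radial graph of a proper function $v$ on $\Omega=\Int(E)\cap\SSp^n$, and the complement of $D(1)$ is $\{t\omega:\omega\in\Omega,\ t>e^{v(\omega)}\}$.

Let $\Sigma$ be any self-expander as in the theorem. The flow $\sqrt t\,\Sigma$ accumulates only on $\partial E\subset D(0)$ as $t\to0$. By the classical avoidance principle, this flow, with $D(0)$ as its time zero slice, is a weak set flow. The level set flow contains every such flow \cite{Whi95}, so $\Sigma\subset D(1)$. That is, $|X|\le e^{v(X/|X|)}$ on $\Sigma$. Proposition \ref{Prop_Exp} gives the reverse inequality, so $\Sigma\subset S$. Since $S$ is connected, $\Sigma=S$.
\end{proof}

\begin{Rem}\label{Rem_det}
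\normalfont
Cui \cite{Cui26} proved that $\bK_m=\{\operatorname{Re}\det Z=0\}\subset\mathbb C^{m\times m}$ is strictly stable and strictly minimizing for every $m\ge2$. To check Definition \ref{Def_strict}, use the isometries $SU(m)\times SU(m)$ to make $z_i$ diagonal, and let $j<m$ be the number of diagonal entries that are $O(s_i)$. If $j=0$, the limit is a hyperplane. If $j\ge1$, the Schur complement formula shows that a positive multiple of $\det(z_i+s_iZ)$ converges to $e^{\mathrm i\theta}\det(Z_0+Z')$. Here $Z'$ is a $j\times j$ block of $Z$, and $Z_0$ is constant. So the limit is a hyperplane or is congruent to $\bK_j\times\RR^k$. Hence Theorem \ref{Thm_Min}\,(3) applies to every $\bK_m$.
\end{Rem}

\appendix
\section{Construction of the Correctors}\label{Sec_App}
\begin{proof}[Proof of Lemma \ref{Lem_corr}]
By homogeneity it suffices to work on $S_0$. There $\cL$ is symmetric with respect to the weight $\phi^2\approx r^{2-\beta-n_0}$, and
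\begin{equation}\label{Equ_power}
\cL r^s=s\,(s-\beta+o(1))\,r^{s-2}\qquad\text{as }r\to\infty .
\end{equation}

(i) Let $\mathcal V$ be the closure of $\cL C_c^\infty(S_0)$ in the space $C_0(S_0)$ of continuous functions vanishing at infinity. A finite measure annihilating $\mathcal V$ has density $z\phi^2$ with $\cL z=0$. Interior estimates give $|z|\le Cr^{\beta-2}$. By \eqref{Equ_power}, $r^{\beta-1}$ is a supersolution outside a compact set. The maximum principle then shows that $z$ attains its supremum, so $z$ is constant. By the Hahn--Banach theorem, $\mathcal V=C_0(S_0)$ if $\beta=2$, because then $\phi\notin L^2$. If $\beta>2$, then $\mathcal V=\{g\in C_0(S_0):\int g\phi^2=0\}$.

Let $g_0=\cL r^2$, which tends to $2(2-\beta)$ at infinity. If $\beta=2$, then $g_0\in\mathcal V$. If $\beta>2$, then $g_0<0$ near infinity, and $\int g_0\phi^2=0$ by the divergence theorem. In that case, cutting off $g_0$ far out and correcting its mean by a small multiple of a fixed bump function gives $g_1\in\mathcal V$ with $g_0-g_1\le\eps/4$.

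In both cases there is $\zeta\in C_c^\infty(S_0)$ with $\cL(r^2+\zeta)\le\eps/2$. Take $\chi=r^2+\zeta+\sup|\zeta|\cdot\eta(r/R)$, where $\eta\ge0$ is a cutoff equal to $1$ on $[0,1]$ and $R$ is large.

(ii) By \eqref{Equ_power}, $\cL r^{\beta+1}\ge cr^{\beta-1}$ for $r\ge R$, if $R$ is large. Solve $\cL\zeta=1$ on a bounded domain containing $\{r\le3R\}$. For small $\delta>0$, the positive function $(2R)^{\beta+1}+\delta\zeta$ is greater than $r^{\beta+1}$ on $\{r\le R\}$, and less than it near $\{r=3R\}$. Let $\chi_1$ be a regularized maximum of these two functions on $\{r\le3R\}$, and $r^{\beta+1}$ outside.
\end{proof}

\end{document}
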